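# Weak type (1,1) maximal and variational inequalities for cubes in high dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the averages of a function over the centred cubes of side $t$ in $\mathbb R^n$. We prove that their maximal operator is of weak type $(1,1)$ with constant $O(n)$. Thus the bound $O(n\log n)$ of Stein and Strömberg is not of the right order for cubes. The $\varrho$-th order variation satisfies the same estimate when $\varrho>2$. The kernel changes monotonicity in $t$ only once, and this controls the variation in a dyadic interval. An entropy inequality then makes the contributions of successive dyadic intervals decay geometrically. Finally, an example raises the lower bound for the constant from $c\,n^{1/4}$ to $c\,n^{1/2}(\log n)^{-3/2}$.

## 1. Introduction

This paper concerns the growth with the dimension of the weak type $(1,1)$ constant of the Hardy–Littlewood maximal operator for cubes. Let $Q(x,t)$ be the closed cube in $\mathbb R^n$, $n\ge2$, with centre $x$ and with sides of length $t$ parallel to the axes. Set
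$$
A_tf(x)=t^{-n}\int_{Q(x,t)}f(y)\,dy,\qquad Mf(x)=\sup_{t>0}A_t|f|(x).
$$
Let $\Theta_n$ be the least constant such that $|\{Mf>\alpha\}|\le\Theta_n\|f\|_1/\alpha$ for all $f\in L^1$ and $\alpha>0$.

In 1983 Stein and Strömberg [13] proved the bound $O(n\log n)$ for every symmetric convex body, and $O(n)$ for the Euclidean ball. Aldaz [1] showed that $\Theta_n\to\infty$, and Aubrun [2] gave a logarithmic rate. Iakovlev and Strömberg [7] obtained $\Theta_n\ge cn^{1/4}$. In contrast, Bourgain [3] proved that the $L^p$ norm of $M$ stays bounded for every $p>1$.

For Euclidean balls, Spector and Stockdale [12] recently reached $O(\sqrt n\log n)$ by a comparison with the heat semigroup. For cubes, as far as we know, the upper bound of 1983 has not been improved, and it has been open whether it gives the true order of $\Theta_n$. Naor and Tao [11] showed that $n\log n$ is optimal in a natural class of metric measure spaces containing all $n$-dimensional normed spaces. Our main result shows that it is not optimal for cubes.

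**Theorem 1.1.** *There is an absolute constant $C$ such that $\Theta_n\le Cn$.*

We obtain this by estimating a larger quantity. For a function $\phi$ on an interval $I$ and $1\le\varrho<\infty$, let
$$
\|\phi\|_{v(\varrho),I}=\sup\Big(\sum_i|\phi(t_i)-\phi(t_{i-1})|^\varrho\Big)^{1/\varrho},
$$
the supremum being over finite increasing sequences in $I$. Seminorms of $A_tf(x)$ are always taken in $t$. For $\varrho>2$, the variation of cube averages is of weak type $(1,1)$ in each fixed dimension; see Jones, Rosenblatt and Wierdl [9]. Bourgain, Mirek, Stein and Wróbel [4] proved dimension-free $L^p$ bounds for $1<p<\infty$.

**Theorem 1.2.** *Let $\varrho>2$. For all $f\in L^1(\mathbb R^n)$ and $\alpha>0$,*
$$
\big|\{x:\|A_tf(x)\|_{v(\varrho),\mathbb R_+}>\alpha\}\big|\le\frac{Cn+C_\varrho}{\alpha}\,\|f\|_1,
$$
*where $C$ is absolute and $C_\varrho$ depends only on $\varrho$.*

We also improve the lower bound.

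**Theorem 1.3.** *There is an absolute constant $c>0$ such that $\Theta_n\ge c\,n^{1/2}(\log n)^{-3/2}$.*

So neither of the two earlier bounds has the right order. We do not determine the exact order of $\Theta_n$.

Our starting point is the device by which Casarino, Ciatti and Sjögren [5, Section 6] treat the global part of the variation of the Ornstein–Uhlenbeck semigroup. If a kernel $K_t$ has a bounded number of intervals of monotonicity in $t$, its total variation is controlled by $\sup_tK_t$. For cubes, this bounds the $L^1$ norm of the variation in a dyadic interval by $Cn\|f\|_1$. After a Calderón–Zygmund decomposition, about $\log n$ dyadic intervals remain for each part of $f$, and adding their contributions gives $n\log n$.

To remove the logarithm, we attach a critical scale to each point, using stopping times at several exponentially large heights. When $t$ exceeds this scale by a factor of order $N^3$, the relevant part of $f$ has small entropy at the scale $t/N$. On most lines parallel to the axes, its mass is then nearly equidistributed between the scales $t/N$ and $t$, so that moving the faces of the cube has little effect. This gives a gain for finitely many increments in $t$, and the device from [5] transfers the gain to the whole variation.

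### 1.1. Structure of the paper

Section 2 contains the estimates for the kernel and reduces Theorems 1.1 and 1.2 to one proposition. The entropy inequality is proved in Section 3. It is applied to a single increment in Section 4, and to the variation in a dyadic interval in Section 5. Section 6 describes the stopping procedures, and Section 7 completes the proof of the upper bounds. Theorem 1.3 is proved in Section 8.

### 1.2. Notation

The constants $c,C$, and those implicit in $\lesssim$ and $\simeq$, are absolute. We write $\operatorname{osc}_I\phi=\sup_I\phi-\inf_I\phi$. The coordinate vectors are $\mathbf e_1,\dots,\mathbf e_n$. Throughout, $L$ is the integer with $n\le2^L<2n$.

## 2. The kernel and the variation seminorm

The variation seminorm decreases with $\varrho$, and it is subadditive when $I$ is split into adjacent closed intervals. For real $\phi$,
$$
\|\phi\|_{v(2),I}^2\le\|\phi\|_{v(1),I}\,\operatorname{osc}_I\phi. \tag{2.1}
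$$

For $h\in L^1$, the function $A_th(x)$ is continuous in $(t,x)$. Put
$$
I_k=[2^k,2^{k+1}],\qquad V_kh(x)=\|A_th(x)\|_{v(2),I_k}.
$$
Writing $A_th=A_{2^k}h+(A_th-A_{2^k}h)$ for $2^k\le t<2^{k+1}$, one gets the usual splitting
$$
\|A_th\|_{v(2),\mathbb R_+}\lesssim\sum_{k\in\mathbb Z}|A_{2^k}h|+\Big(\sum_{k\in\mathbb Z}(V_kh)^2\Big)^{1/2}. \tag{2.2}
$$
If $h\ge0$, then
$$
A_sh\le(t/s)^nA_th,\qquad 0<s\le t. \tag{2.3}
$$

The next lemma is the version for cubes of the argument in [5].

**Lemma 2.1.** *Let $h\in L^1$ and $0<a<b$. Then*
$$
\int\|A_th(x)\|_{v(1),[a,b]}\,dx\le2\big(1+n\log(b/a)\big)\|h\|_1. \tag{2.4}
$$
*If $b\le(1+1/n)a$, then also*
$$
\|A_th(x)\|_{v(1),[a,b]}\le2e\,A_b|h|(x). \tag{2.5}
$$

*Proof.* For fixed $y$, the kernel $K_t(y)=t^{-n}\mathbf 1_{Q(0,t)}(y)$ vanishes for $t<2|y|_\infty$, jumps up, and then decreases. Its total variation in $[a,b]$ is thus at most $2K^*(y)$, where $K^*=\sup_{a\le t\le b}K_t$. Hence
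$$
\|A_th\|_{v(1),[a,b]}\le2K^**|h|.
$$
Now $K^*(y)=\max(a,2|y|_\infty)^{-n}\mathbf 1_{Q(0,b)}(y)$. This function has integral $1+n\log(b/a)$ and is at most $(b/a)^nK_b(y)$. ∎

### 2.1. Simplifications

It is enough to consider $f\ge0$ and, by homogeneity, one fixed value of $\alpha$. We shall prove the following.

**Proposition 2.2.** *Every nonnegative $f\in L^1$ can be written $f=g+b$, with $0\le g\le2$, $\|g\|_1=\|f\|_1$ and*
$$
\big|\{x:\|A_tb(x)\|_{v(2),\mathbb R_+}>1\}\big|\lesssim n\|f\|_1 .
$$

Since $A_tb\to0$ as $t\to\infty$, we have $Mf\le2+\|A_tb\|_{v(2),\mathbb R_+}$. So the proposition implies Theorem 1.1.

For Theorem 1.2 we also use the case $p=2$ of [4, Theorem 1.1]. It states that for $\varrho>2$ the $L^2$ norm of $\|A_tg\|_{v(\varrho),\mathbb R_+}$ is at most $C_\varrho\|g\|_2$, with $C_\varrho$ independent of $n$. As $\|g\|_2^2\le2\|f\|_1$, Chebyshev's inequality takes care of $g$.

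## 3. An entropy inequality

Let $A_t^\nu$ denote the average over the centred interval of length $t$ in the variable $x_\nu$ alone. For $0\le h\in L^1$, put
$$
h_{\nu,t}=\Big(\prod_{\mu\ne\nu}A_t^\mu\Big)h,\qquad\text{so that}\qquad A_th=A_t^\nu h_{\nu,t}.
$$

Fix $r>0$ and an even integer $N$, and let $\sigma=r/N$. Divide $[-r/2,r/2]$ into $N$ equal intervals, with midpoints $c_1,\dots,c_N$. The function
$$
d_\nu(x)=\frac1N\sum_{j=1}^N\big|A_\sigma^\nu h_{\nu,r}(x+c_j\mathbf e_\nu)-A_rh(x)\big| \tag{3.1}
$$
measures how unevenly $h$ is distributed among the $N$ slabs of $Q(x,r)$ perpendicular to $\mathbf e_\nu$.

**Lemma 3.1.** *For every $\varepsilon>0$,*
$$
\sum_{\nu=1}^n\int\frac{d_\nu^2}{\varepsilon+A_rh}\,dx\le2\|h\|_1\log\Big(1+\frac{\|A_\sigma h\|_\infty}{\varepsilon}\Big).
$$

The telescoping in the proof is that of Han's inequality [6], combined with the submodularity of the entropy of sums [10].

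*Proof.* Let $\Phi(s)=(\varepsilon+s)\log(1+s/\varepsilon)-s$. For $s\ge0$ one has $0\le\Phi(s)\le s\log(1+s/\varepsilon)$. For nonnegative $v\in L^1\cap L^\infty$, define
$$
\mathcal E(v)=\int\Phi(v)\,dx,\qquad T_\nu v(x)=\frac1N\sum_jv(x+c_j\mathbf e_\nu),\qquad G_\nu(v)=\mathcal E(v)-\mathcal E(T_\nu v).
$$
Set $w_j=\varepsilon+v(x+c_j\mathbf e_\nu)$ and $\bar w=N^{-1}\sum_jw_j$. Then
$$
G_\nu(v)=\int\frac1N\sum_jw_j\log\frac{w_j}{\bar w}\,dx. \tag{3.2}
$$
The integrand is a convex function of $(w_1,\dots,w_N)$, by the log-sum inequality. Thus $G_\nu$ is convex and translation invariant, and therefore $G_\nu(T_\mu v)\le G_\nu(v)$ for all $\mu$.

Take $v=A_\sigma h$ and $v_\nu=(\prod_{\mu\ne\nu}T_\mu)v$. Since $T_\mu A_\sigma^\mu=A_r^\mu$, we have $v_\nu=A_\sigma^\nu h_{\nu,r}$ and $T_\nu v_\nu=A_rh$. Further,
$$
\sum_\nu G_\nu(v_\nu)\le\sum_\nu G_\nu(T_1\cdots T_{\nu-1}v)=\mathcal E(v)-\mathcal E(A_rh)\le\|h\|_1\log\Big(1+\frac{\|v\|_\infty}\varepsilon\Big).
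$$
Pinsker's inequality for the probabilities $w_j/(N\bar w)$ gives
$$
\frac1{\bar w}\Big(\frac1N\sum_j|w_j-\bar w|\Big)^2\le\frac2N\sum_jw_j\log\frac{w_j}{\bar w}.
$$
Applying this in (3.2) with $v_\nu$ in place of $v$, we obtain $\int d_\nu^2/(\varepsilon+A_rh)\,dx\le2G_\nu(v_\nu)$. ∎

## 4. The increments of $A_th$

### 4.1. A lemma on the line

Let $F>0$ be locally integrable on $\mathbb R$, and keep $r$, $N$, $\sigma$ as above. We call $[x-r/2,x+r/2]$ the window at $x$, and denote by $W(x)$ the mean of $F$ in it. Divide this window into $N$ equal cells. Let $d(x)$ be the average over these cells of $|w-W(x)|$, where $w$ denotes the mean of $F$ in a cell.

**Lemma 4.1.** *Let $\Sigma\subset[x-r,x+r]$ be a closed interval, and put $\overline W=\max_\Sigma W$. Then*
$$
\operatorname{osc}_\Sigma W\lesssim\frac{\overline W}{N}+\Big(\frac{\overline W}{r}\int_{x-3r}^{x+3r}\frac{d(z)^2}{W(z)}\,dz\Big)^{1/2}.
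$$

*Proof.* Let $|z-x|\le r/2$, and set $z_l=z+lr/2$ for $|l|\le4$. The cells of the nine windows at the points $z_l$ belong to one grid, and they cover $[x-2r,x+2r]$. Put
$$
D=\sum_ld(z_l),\qquad \Lambda=\max_lW(z_l).
$$
Two consecutive windows have $N/2$ cells in common. Averaging over these cells gives
$$
|W(z_l)-W(z_{l+1})|\le2d(z_l)+2d(z_{l+1}).
$$
Hence $|W(z_l)-\Lambda|\le4D$ for every $l$. The sum of $|w-\Lambda|/N$ over all the cells is therefore at most $37D$.

The window at a point of $\Sigma$ contains $N-1$ of these cells and is covered by $N+1$ of them. Since $F$ is positive,
$$
|W-\Lambda|\le\beta\Lambda\quad\text{on }\Sigma,\qquad\text{where }\ \beta=\frac{37D}\Lambda+\frac1N.
$$
It follows that $\operatorname{osc}_\Sigma W\le2\beta\overline W$. Because $d\le2W$, we also have $\beta\lesssim1$, and so $\overline W\lesssim\Lambda$. Thus
$$
\operatorname{osc}_\Sigma W\lesssim\frac{\overline W}N+\Big(\overline W\,\frac{D^2}\Lambda\Big)^{1/2}\lesssim\frac{\overline W}N+\Big(\overline W\sum_l\frac{d(z_l)^2}{W(z_l)}\Big)^{1/2}.
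$$
Finally, choose $z$ so that the last sum does not exceed its mean over $|z-x|\le r/2$. ∎

### 4.2. One increment

Let $k\in\mathbb Z$ and $1\le i\le L$. We say that a nonnegative function $h\in L^1$ is *of class $(k,i)$* if
$$
\|A_\sigma h\|_\infty\le\exp(3n2^{-i})\qquad\text{for all }\sigma\ge2^{k-i}.
$$

**Proposition 4.2.** *Let $h$ be of class $(k,i)$, and put $N=2^i$, $\varepsilon=1/N$ and $u_t=A_th$. If $t,t'\in I_k$ and $t<t'\le(1+1/n)t$, then*
$$
\int\frac{(u_{t'}-u_t)^2}{\varepsilon+u_{t'}}\,dx\lesssim n\,\frac{t'-t}{t}\,N^{-1/3}\|h\|_1. \tag{4.1}
$$

*Proof.* Write $U_s=\varepsilon+u_s$. For $t\le s\le t'$ we have $u_s\le eu_{t'}$ by (2.3), and in the same way $h_{\nu,s}\le eh_{\nu,t'}$. The continuous function $q=U_t/U_{t'}$ thus takes values in $(0,e]$. The left-hand side of (4.1) equals
$$
\int(1-q)(u_{t'}-u_t)\,dx.
$$

Let $S_s^\nu\phi(x)$ be the mean of the two values $\phi(x\pm\frac s2\mathbf e_\nu)$. Differentiation in $L^1$ gives
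$$
s\,\frac{du_s}{ds}=\sum_\nu(S_s^\nu-A_s^\nu)\,h_{\nu,s}.
$$
We integrate this in $s$ and move the symmetric operators $S_s^\nu-A_s^\nu$ onto $1-q$. Both $S_s^\nu$ and $A_s^\nu$ are averages over subsets of the segment
$$
\Sigma_\nu(x)=x+[-t'/2,t'/2]\,\mathbf e_\nu.
$$
So the left-hand side of (4.1) is at most
$$
e\,\frac{t'-t}{t}\sum_\nu\int h_{\nu,t'}(x)\,\operatorname{osc}_{\Sigma_\nu(x)}q\;dx. \tag{4.2}
$$

Let $\overline U_\nu(x)$ be the maximum of $U_{t'}$ on $\Sigma_\nu(x)$, attained at $x^*$. For $y\in\Sigma_\nu(x)$,
$$
\big(q(y)-q(x^*)\big)\,\overline U_\nu(x)=U_t(y)-U_t(x^*)+q(y)\big(U_{t'}(x^*)-U_{t'}(y)\big).
$$
Consequently
$$
\operatorname{osc}_{\Sigma_\nu(x)}q\lesssim\frac{\operatorname{osc}_{\Sigma_\nu(x)}U_t+\operatorname{osc}_{\Sigma_\nu(x)}U_{t'}}{\overline U_\nu(x)}. \tag{4.3}
$$

Fix $r\in\{t,t'\}$, and define $d_\nu$ by (3.1). We apply Lemma 4.1 to $F=\varepsilon+h_{\nu,r}$ on the line through $x$ in the direction $\mathbf e_\nu$. There $W=U_r$, $d=d_\nu$ and $\overline W\le e\overline U_\nu(x)$. We get
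$$
\frac{\operatorname{osc}_{\Sigma_\nu(x)}U_r}{\overline U_\nu(x)}\lesssim\frac1N+\Big(\frac{\Delta_\nu(x)}{\overline U_\nu(x)}\Big)^{1/2},
\qquad
\Delta_\nu(x)=\frac1r\int_{-3r}^{3r}\frac{d_\nu^2}{U_r}(x+\tau\mathbf e_\nu)\,d\tau. \tag{4.4}
$$

On any segment $\Sigma_\nu(x_0)$ one has $\overline U_\nu\ge U_{t'}(x_0)$, while the integral of $h_{\nu,t'}$ along this segment is $t'u_{t'}(x_0)$. The integral of $h_{\nu,t'}/\overline U_\nu$ along the segment is thus at most $t'\le2r$. Six such segments cover any parallel segment of length $6r$, so Fubini's theorem gives
$$
\int h_{\nu,t'}\,\frac{\Delta_\nu}{\overline U_\nu}\,dx\lesssim\int\frac{d_\nu^2}{U_r}\,dx. \tag{4.5}
$$

Since $r/N\ge2^{k-i}$ and $N<2n$, Lemma 3.1 implies
$$
\sum_\nu\int\frac{d_\nu^2}{U_r}\,dx\le2\Big(\frac{3n}N+\log(2N)\Big)\|h\|_1\lesssim nN^{-2/3}\|h\|_1. \tag{4.6}
$$
Each $h_{\nu,t'}$ has integral $\|h\|_1$. By (4.3)–(4.6) and the Cauchy–Schwarz inequality, the sum in (4.2) is at most a constant times
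$$
\frac nN\|h\|_1+\big(n\|h\|_1\big)^{1/2}\big(nN^{-2/3}\|h\|_1\big)^{1/2}\lesssim nN^{-1/3}\|h\|_1 .
$$
This proves (4.1). ∎

## 5. The variation in a dyadic interval

We now use Lemma 2.1 to pass from increments to the variation.

**Proposition 5.1.** *Let $h$ be of class $(k,i)$. Then $V_kh\le P+R$, where $P,R\ge0$ and*
$$
\|P\|_1+\|R\|_2^2\lesssim n\,2^{-i/18}\|h\|_1. \tag{5.1}
$$
*For $i\in\{-1,0\}$ the same conclusion holds for every $h\in L^1$.*

*Proof.* The last assertion follows from (2.4), with $R=0$. For $i\ge1$, keep the notation of Proposition 4.2 and set
$$
R=\|\min(u_t,\varepsilon)\|_{v(2),I_k},\qquad P=\|(u_t-\varepsilon)_+\|_{v(2),I_k}.
$$
By (2.1) and (2.4), $\|R\|_2^2\lesssim\varepsilon n\|h\|_1$, which is enough.

To estimate $P$, divide $I_k$ into $n$ equal closed intervals. Let $J$ be one of them, with right endpoint $\tau$. Then $u_t\le eu_\tau$ for $t\in J$. So $(u_t-\varepsilon)_+$ vanishes for all $t\in J$ outside the set
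$$
X=\{x:u_\tau(x)>\varepsilon/e\},\qquad\text{for which}\qquad\varepsilon|X|\le e\|h\|_1.
$$

Divide $J$ further into $S=\lceil N^{1/9}\rceil$ equal parts, by points $s_0<\dots<s_S$. For $s_{l-1}\le t\le s_l$, (2.3) gives
$$
e^{-1/S}u_{s_{l-1}}\le u_t\le e^{1/S}u_{s_l}.
$$
Therefore
$$
\operatorname{osc}_J(u_t-\varepsilon)_+\le\mathbf 1_X\sum_{l=1}^S|u_{s_l}-u_{s_{l-1}}|+\frac{C}{S}\,u_\tau. \tag{5.2}
$$
From the Cauchy–Schwarz inequality and Proposition 4.2 we obtain
$$
\int_X|u_{s_l}-u_{s_{l-1}}|\,dx\lesssim\Big(\frac{N^{-1/3}}S\|h\|_1\Big)^{1/2}\Big(\int_X(\varepsilon+u_{s_l})\,dx\Big)^{1/2}\lesssim S^{-1/2}N^{-1/6}\|h\|_1.
$$
The left-hand side of (5.2) thus has $L^1$ norm at most
$$
C\big(S^{1/2}N^{-1/6}+S^{-1}\big)\|h\|_1\lesssim N^{-1/9}\|h\|_1.
$$

By (2.1) and (2.5),
$$
\|(u_t-\varepsilon)_+\|_{v(2),J}\lesssim\big(u_\tau\,\operatorname{osc}_J(u_t-\varepsilon)_+\big)^{1/2}.
$$
By Cauchy–Schwarz again, this has $L^1$ norm at most $CN^{-1/18}\|h\|_1$. Summing over the $n$ intervals $J$ gives the bound for $P$. ∎

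## 6. Two stopping procedures

From now until the end of Section 7, $f\ge0$ is a fixed function in $L^1$.

### 6.1. The critical scale

For $0\le i\le L$, call a dyadic cube *$i$-heavy* if the mean of $f$ in it exceeds $\exp(n2^{-i})$. Let $\kappa(y)$ be the largest value of $j-i$ such that $y$ lies in an $i$-heavy cube of side $2^j$. If $y$ lies in no heavy cube, set $\kappa(y)=-\infty$. The maximum exists otherwise, since heavy cubes have bounded volume.

Let $E_1$ be the union, over all $i$ and all $i$-heavy cubes $Q$, of the closed concentric dilates $(1+2^{-i})Q$.

**Lemma 6.1.**

(a) $|E_1|\le(L+1)\|f\|_1$.

(b) *If $x\notin E_1$, $t\in I_k$ and $\kappa(y)>k$, then $y\notin Q(x,t)$.*

(c) *If $1\le i\le L$ and $0\le h\le f\,\mathbf 1_{\{\kappa\le k-3i-1\}}$, then $h$ is of class $(k,i)$.*

*Proof.* (a) For each $i$ it suffices to dilate the maximal $i$-heavy cubes. These are disjoint, with total measure at most $\exp(-n2^{-i})\|f\|_1$. The dilation multiplies volumes by $(1+2^{-i})^n\le\exp(n2^{-i})$.

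(b) The point $y$ lies in an $i$-heavy cube $Q$ of side $2^j$, with $j-i\ge k+1$. Hence $Q(y,2^{k+1})\subset(1+2^{-i})Q\subset E_1$.

(c) A dyadic cube of side $2^{k-2i}$ which meets $\{\kappa\le k-3i-1\}$ is not $i$-heavy. So $h$ has mean at most $\exp(n2^{-i})$ in every dyadic cube of this side. Those which meet $Q(x,\sigma)$ are contained in $Q(x,\sigma+2^{k-2i+1})$. For $\sigma\ge2^{k-i}$ this yields
$$
A_\sigma h(x)\le\exp(n2^{-i})\,(1+2^{1-i})^n\le\exp(3n2^{-i}).\qquad∎
$$

### 6.2. The Calderón–Zygmund decomposition

As in Janakiraman [8], we pass from one generation of dyadic cubes to the next by bisecting one side at a time. Each resulting box is half of its parent. Its sides have lengths $2^j$ or $2^{j-1}$, where $2^j$ is the longest side, and we call $j$ its order.

Select the maximal boxes $\Pi$ in which the mean of $f$ exceeds $1$. These means are at most $2$, and $\sum|\Pi|\le\|f\|_1$. Let $g$ equal the mean of $f$ in each selected box, and let $g=f$ elsewhere. Put $b=f-g$. Then $0\le g\le2$ a.e. and $\|g\|_1=\|f\|_1$. For each selected box,
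$$
\int_\Pi b=0,\qquad\int_\Pi|b|\le2\int_\Pi f\le4|\Pi|.
$$

Let $\Omega_j$ be the union of the selected boxes of order $j$, and put $b_j=b\,\mathbf 1_{\Omega_j}$. Let $E_2$ be the union of the closed dilates $(1+1/n)\Pi$. Then $|E_2|\le e\|f\|_1$, and
$$
A_tb_j(x)=0\qquad\text{if }x\notin E_2\text{ and }t\le2^{j-L-1}. \tag{6.1}
$$

## 7. The variation of the bad part

We prove Proposition 2.2. The set $E=E_1\cup E_2$ has measure at most $Cn\|f\|_1$, so we only consider points outside $E$. We estimate the two terms in (2.2), with $h=b$.

### 7.1. The dyadic values of $t$

If $|y-y'|_\infty\le2^j$, then $\|K_t(\cdot-y)-K_t(\cdot-y')\|_1\le2n2^j/t$. Since $b$ has integral zero in each selected box, it follows that
$$
\|A_{2^k}b_j\|_1\le\min(1,2n2^{j-k})\|b_j\|_1.
$$
Together with (6.1), this gives
$$
\int_{\mathbb R^n\setminus E}\sum_k|A_{2^k}b|\,dx\lesssim L\|f\|_1. \tag{7.1}
$$

It remains to treat $V_kb$. Let $B_k$ be the union of the $\Omega_j$ with $k-3L<j<k+L+2$. Each point belongs to at most $4L+1$ of the sets $B_k$. By (6.1), outside $E$ we have
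$$
V_kb\le\sum_{m\ge3L}V_kb_{k-m}+V_k(g\mathbf 1_{B_k})+V_k(f\mathbf 1_{B_k}). \tag{7.2}
$$

### 7.2. The small boxes

This step follows the classical pattern; cf. [9]. Let $m\ge3L$ and $t\in I_k$. Only boxes meeting the boundary of $Q(x,t)$ contribute to $A_tb_{k-m}(x)$. They lie between the cubes $Q(x,(1\pm\eta)t)$, where $\eta=2^{1-m}\le1/n$. Hence
$$
|A_tb_{k-m}(x)|\le4\big((1+\eta)^n-(1-\eta)^n\big)\lesssim n2^{-m}.
$$
Now (2.1) and (2.4) imply $\|V_kb_{k-m}\|_2^2\lesssim n^22^{-m}\|b_{k-m}\|_1$. By Minkowski's inequality,
$$
\Big\|\Big(\sum_k\Big(\sum_{m\ge3L}V_kb_{k-m}\Big)^2\Big)^{1/2}\Big\|_2\lesssim\sum_{m\ge3L}n2^{-m/2}\|f\|_1^{1/2}\lesssim\|f\|_1^{1/2}. \tag{7.3}
$$

### 7.3. The boxes of intermediate size

Define
$$
\begin{aligned}
h_{k,i}&=f\,\mathbf 1_{B_k\cap\{k-3i-3\le\kappa\le k-3i-1\}},\qquad -1\le i<L,\\
h_{k,L}&=f\,\mathbf 1_{B_k\cap\{\kappa\le k-3L-1\}},\\
h_{k,L+1}&=g\,\mathbf 1_{B_k}.
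\end{aligned}
$$
By Lemma 6.1(b), the last two terms in (7.2) have sum at most $\sum_{i=-1}^{L+1}V_kh_{k,i}$ outside $E$.

For $1\le i\le L$, the function $h_{k,i}$ is of class $(k,i)$ by Lemma 6.1(c). The function $h_{k,L+1}$ is of class $(k,L)$, because $2\le\exp(3n2^{-L})$. Moreover,
$$
\sum_k\|h_{k,i}\|_1\le
\begin{cases}3\|f\|_1,& i<L,\\ (4L+1)\|f\|_1,& i\ge L.\end{cases}
$$
Proposition 5.1 therefore gives $V_kh_{k,i}\le P_{k,i}+R_{k,i}$, where for every $-1\le i\le L+1$
$$
\sum_k\big(\|P_{k,i}\|_1+\|R_{k,i}\|_2^2\big)\lesssim n\,(i+2)\,2^{-i/18}\|f\|_1.
$$

It follows that
$$
\Big(\sum_k\Big(\sum_iV_kh_{k,i}\Big)^2\Big)^{1/2}\le\mathcal P+\mathcal R,
\qquad
\mathcal P=\sum_{i,k}P_{k,i},\quad\mathcal R=\sum_i\Big(\sum_kR_{k,i}^2\Big)^{1/2}.
$$
Summing the convergent series in $i$, we find
$$
\|\mathcal P\|_1\lesssim n\|f\|_1,\qquad\|\mathcal R\|_2\lesssim\big(n\|f\|_1\big)^{1/2}. \tag{7.4}
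$$

Proposition 2.2 now follows from (2.2), (7.1)–(7.4) and Chebyshev's inequality. This completes the proofs of Theorems 1.1 and 1.2. ∎

## 8. A lower bound

In this section we prove Theorem 1.3. As in [1, 2, 7], the example is periodic and of product form. We replace the lattice of point masses used there by a product of cosine factors with many different frequencies. Since $\Theta_n\ge1$, we may assume that $n$ is large.

### 8.1. The example

Let $B$ be a large absolute constant, to be chosen, and put
$$
J=\big\lfloor(n/(B\log n))^{1/2}\big\rfloor,\qquad m=\lfloor n/J\rfloor,\qquad H=m/J\simeq B\log n.
$$
Label $m(J-1)$ of the coordinates as $x_{j,\mu}$, with $1\le j<J$ and $1\le\mu\le m$. Define
$$
F(x)=\prod_{j,\mu}\Big(1+\frac jJ\cos2\pi jx_{j,\mu}\Big).
$$
This is a nonnegative function on $\mathbb T^n=\mathbb R^n/\mathbb Z^n$ with integral $1$.

For $1\le k<J$, let $t_k=1+k/J$ and $u_k=A_{t_k}F$. Then
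$$
u_k(x)=\prod_{j,\mu}\big(1+a_{kj}\cos2\pi jx_{j,\mu}\big),\qquad a_{kj}=\frac{(-1)^j\sin(\pi jk/J)}{\pi Jt_k}.
$$
The discrete sine functions satisfy
$$
\sum_{j=1}^{J-1}\sin\frac{\pi jk}J\,\sin\frac{\pi jl}J=\frac J2\,\delta_{kl}.
$$
Hence $m\sum_ja_{kj}^2\simeq H$, and for $k\ne l$
$$
\int_{\mathbb T^n}u_ku_l\,dx=\prod_j\Big(1+\frac{a_{kj}a_{lj}}2\Big)^m\le\exp\Big(\frac m2\sum_ja_{kj}a_{lj}\Big)=1. \tag{8.1}
$$

### 8.2. End of the proof of Theorem 1.3

Under the probability measure $u_k\,dx$, the function $\log u_k$ is a sum of the independent variables $\log(1+a_{kj}\cos2\pi jx_{j,\mu})$. Here $|a_{kj}|\le1/2$. Since $(1+s)\log(1+s)-s\simeq s^2$ for $|s|\le1/2$, each variable has mean $\simeq a_{kj}^2$. Its variance is at most $Ca_{kj}^2$.

Thus $\log u_k$ has mean $\simeq H$ and variance at most $CH$. If $B$ is large enough, Chebyshev's inequality shows that
$$
\log n<\log u_k\le CH
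$$
with probability at least $1/2$.

Split this range into $O(H)$ intervals of length one. By the pigeonhole principle, there is an $\alpha\ge n$ such that
$$
\sum_k\int_{\{\alpha<u_k\le e\alpha\}}u_k\,dx\gtrsim\frac JH.
$$
The sets $Y_k=\{x\in\mathbb T^n:u_k(x)>\alpha\}$ then satisfy $\alpha\sum_k|Y_k|\gtrsim J/H$. By (8.1), $|Y_k\cap Y_l|\le\alpha^{-2}$ for $k\ne l$. Since $J^2\le n\le\alpha$, we conclude that
$$
\alpha\,\Big|\bigcup_kY_k\Big|\ge c\,\frac JH-\frac{J^2}\alpha\gtrsim\frac{n^{1/2}}{(\log n)^{3/2}}. \tag{8.2}
$$

Finally, take $f=F\,\mathbf 1_{[-1,T+1]^n}$ with $T$ a positive integer. As $t_k<2$, we have $A_{t_k}f=u_k$ in $[0,T]^n$. Hence
$$
\alpha\,T^n\Big|\bigcup_kY_k\Big|\le\Theta_n(T+2)^n.
$$
Letting $T\to\infty$ and using (8.2), we obtain Theorem 1.3. ∎
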